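\documentclass[11pt]{article}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\re}{Re}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ab}{\mathrm{ab}}

\title{Shafarevich's Finite Generation Question for\\ Prosolvable $\pi$-Extensions of Number Fields}
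\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every number field $K$ and every finite set of primes
$\pi$, the maximal unramified prosolvable pro-$\pi$ extension of $K$ has
a topologically finitely generated and finitely presented Galois group.
Tame ramification at finitely many places may also be allowed.
More generally, every prosolvable pro-$\pi$ extension $L/K$ satisfies
\[
 d\bigl(\Gal(L/K)\bigr)\le C_\pi\,[K:\Q]\,(1+\log\rd_L),
\]
where $d$ is the generator rank and $\rd_L$ is the root discriminant.
This answers Shafarevich's finite generation question for these groups.
The proof rests on two estimates that are uniform in the dimension.
We show that the regulator of any algebraic torus of dimension $n$ over
$\Q$ is at least $c^n$ for an absolute constant $c>0$. We also bound the
value at $s=1$ of a solvable Artin $L$-function exponentially in its
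degree when the root discriminant is bounded. All results are unconditional.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and basic notation}

Let $K$ be a number field, let $S$ be a finite set of its finite places,
and let $G_{K,S}$ be the Galois group of the largest extension of $K$
in which no finite place outside $S$ ramifies. Guided by the fundamental
groups of curves, Shafarevich \cite{Shafarevich} asked in 1962 whether
$G_{K,S}$ is topologically finitely generated. Class field theory gives
a positive answer for the maximal pro-$p$ quotients, and likewise for the
maximal pronilpotent quotient, because generators of such groups can be
read off from the abelianization. Ihara \cite{Ihara} showed that
$G_{K,\varnothing}$ is generated by finitely many conjugacy classes,
and Liu \cite{Liu} showed that $G_{K,S}$ is finitely presented if it is
finitely generated.

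Recent progress has concerned random models of these groups. Pagano and
Shusterman \cite{PaganoShusterman} used crown theory to prove that a
large class of random profinite groups are finitely generated with
probability one. Shusterman and Zimmerman \cite{ShustermanZimmerman}
determined the tail of the generator rank, and proved almost-sure finite
presentation, for the Sawin--Wood model \cite{SawinWood} of unramified
Galois groups. We start from the same reduction as these papers: a
solvable group that needs many generators has an irreducible module $V$
for which $\dim H^1/\dim V$ is large. In the models, such a module is
improbable. Our aim is to exclude it for actual number fields.

Write $d(G)$ for the least number of topological generators of a
profinite group $G$. For a set of primes $\pi$, a \emph{$\pi$-group} is a
finite group whose order has all its prime factors in $\pi$, and a
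\emph{pro-$\pi$ group} is an inverse limit of $\pi$-groups. Let $D_E$ be
the absolute value of the discriminant of a number field $E$, and put
$\rd_E=D_E^{1/[E:\Q]}$. For an algebraic extension $L$ of $\Q$, let
$\rd_L$ be the supremum of $\rd_E$ over the number fields $E\subseteq L$.
For a Galois extension $L/K$, put
\[
 \gamma(L/K)=[K:\Q]\,(1+\log\rd_L).
\]
This quantity plays the role of the genus of the base curve, corrected
for ramification. The letters $C$ and $c$ without subscripts denote
positive absolute constants, which may change from line to line.

\begin{theorem}\label{thm:rank}
For every finite set of primes $\pi$ there is a constant $C_\pi$ with the
following property. If $K$ is a number field and $L/K$ is a Galois
extension, finite or infinite, whose group is prosolvable and pro-$\pi$, then
\[
 d\bigl(\Gal(L/K)\bigr)\le C_\pi\,\gamma(L/K).
\]
In particular, $\Gal(L/K)$ is topologically finitely generated whenever
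$\rd_L<\infty$.
\end{theorem}

Let $\cG^\pi_{K,S}$ be the largest prosolvable pro-$\pi$ quotient of
$G_{K,S}$ in which all ramification is tame. The tameness condition is
vacuous when no place of $S$ lies over a prime in $\pi$, for example
when $S=\varnothing$. The solvability condition is vacuous when
$|\pi|\le2$, by Burnside's theorem, and when $2\notin\pi$, by the
Feit--Thompson theorem.

\begin{theorem}\label{thm:presentation}
For every number field $K$ and all finite sets $S$ and $\pi$, the
profinite group $\cG^\pi_{K,S}$ is finitely presented, and
\[
 d(\cG^\pi_{K,S})\le
 C_\pi\Bigl([K:\Q]+\log D_K+\sum_{v\in S}\log Nv\Bigr).
\]
\end{theorem}

Theorems~\ref{thm:rank} and~\ref{thm:presentation} are proved in
Section~\ref{sec:generation}. To our knowledge, finite generation was not
known even for $S=\varnothing$ and $|\pi|=2$. For $K=\Q$, Harbater
\cite{Harbater} conjectured that the group of a tame Galois extension
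ramified only at primes dividing $N$ has at most $\log N+O(1)$ generators;
some cases were proved by Pollak \cite{Pollak}.
Theorem~\ref{thm:presentation} gives this bound, up to the factor $C_\pi$,
for all solvable $\pi$-groups. Shusterman and Zimmerman ask whether the
maximal unramified pro-odd extension of a real quadratic field has a
virtually pronilpotent Galois group. A positive answer would force its
order to involve only finitely many primes. By
Theorem~\ref{thm:presentation}, this weaker property already implies
finite presentation.

The cohomological estimate behind these theorems holds for all solvable
groups, with no restriction on the primes. A \emph{$G$-lattice} is a
$\Z[G]$-module that is free of finite rank over $\Z$.

\begin{theorem}\label{thm:cohomology}
Let $L/K$ be a finite Galois extension of number fields with solvable
group $G$. If a finite $G$-module $V$ is a quotient of a $G$-lattice of
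rank $r$, then
\[
 \log|H^1(G,V)|\le C\,\gamma(L/K)\,\bigl(r+\log|V|\bigr).
\]
\end{theorem}

This is a number-field counterpart of the bound for $H^1$ given by the
Grothendieck--Ogg--Shafarevich formula. For permutation modules, it
follows from Minkowski's bound for the class numbers of the intermediate
fields. The difficulty lies in modules that are far from being induced,
such as the $2^t$-dimensional tensor product of the natural modules of
$t$ copies of $\mathrm{SL}_2(\F_3)$. In Section~\ref{sec:cohomology} we
replace the intermediate fields by algebraic tori and use the class
number formula for a torus. Tsimerman \cite{Tsimerman} and Ullmo--Yafaev
\cite{UllmoYafaev} estimated the terms of that formula in fixed dimension.
We need estimates that lose only a constant factor for each unit of
dimension. They are provided by the next two theorems.

For a torus $T$ over $\Q$, let $R_T$ be its regulator and $w_T$ the
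number of its torsion units; the definitions are recalled in
Section~\ref{subsec:units}.

\begin{theorem}\label{thm:regulator}
There is an absolute constant $c>0$ such that every algebraic torus $T$
over $\Q$ satisfies
\[
 R_T/w_T\ge c^{\dim T}.
\]
\end{theorem}

Exponential lower bounds, with good constants, are due to Zimmert
\cite{Zimmert} for regulators of number fields and to Friedman and
Skoruppa \cite{FriedmanSkoruppa} for relative regulators. These correspond
to tori whose character lattices are essentially permutation lattices.
Our proof, in Section~\ref{sec:regulator}, uses an interpolation
determinant in the tradition of Laurent \cite{Laurent} and Bombieri--Pila
\cite{BombieriPila}. In place of a zero estimate, we arrange for the
matrix to be diagonally dominant at one complex embedding. This depends
on the work of Regev and Stephens-Davidowitz \cite{RegevSD} on covering
radii, and on the solution of Bourgain's slicing problem by Klartag and
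Lehec \cite{KlartagLehec}.

\begin{theorem}\label{thm:Lvalue}
Let $L/K$ be a finite Galois extension of number fields with solvable
group $G$, and let $\chi$ be a complex character of $G$ with no trivial
constituent. Then
\[
 \log|L(1,\chi)|\le C\,\gamma(L/K)\,\chi(1).
\]
\end{theorem}

The proof is in Section~\ref{sec:Lvalue}. It does not assume Artin's
holomorphy conjecture. Cho, Lemke Oliver and Zaman \cite{ChoLemkeOliverZaman}
give unconditional bounds for such values in terms of the discriminant.
What matters here is that the bound does not grow with $|G|$.

Shafarevich's question for the whole of $G_{K,S}$ remains open. Our
argument does not cover nonsolvable groups, wild ramification with
unbounded root discriminant, or infinite sets $\pi$. The finiteness of
$\pi$ enters the generator bound only through Lemma~\ref{lem:lift},
which produces a lattice of rank comparable to $\dim V$. A positive
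answer to the following question would remove that restriction.

\begin{question}
Does Theorem~\ref{thm:cohomology} remain true without the term $r$?
\end{question}

\section{Discriminants and Euclidean lattices}

\subsection{Consequences of a bound on the root discriminant}

Let $L/K$ be a finite Galois extension with group $G$, and put
$\gamma=\gamma(L/K)$. For a character $\chi$ of $G$ with Artin conductor
$\mathfrak f(\chi)$, write $\fc(\chi)=D_K^{\chi(1)}N\mathfrak f(\chi)$.

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item Every intermediate field $E$ satisfies
$[E:\Q]+\log D_E\le\gamma(L/E)=[E:K]\gamma$. If $E/K$ is Galois, then
$\gamma(E/K)\le\gamma$.
\item At most $3\gamma$ finite places of $K$ ramify in $L$, and
$\log\fc(\chi)\le3\gamma\chi(1)$ for every character $\chi$.
\item We have $\log|G^\ab|\le4\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
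Part (1) follows from $\rd_E\le\rd_L$. For a finite place $v$ of $K$,
let $G_0\supseteq G_1\supseteq\cdots$ be the ramification groups at a place
above $v$, and put $b_v=\sum_{G_i\ne1}|G_i|/|G_0|$. The exponent of $v$ in
the relative discriminant is
\[
 \frac{|G|}{|G_0|}\sum_{i\ge0}(|G_i|-1)\ge\frac{|G|\,b_v}{2}.
\]
Hence $\sum_vb_v\log Nv\le2\gamma$. We have $b_v\ge1$ at every ramified
place, and the exponent of $v$ in $\mathfrak f(\chi)$ is at most
$b_v\chi(1)$. This proves (2).

The last bound also shows that the finite part of the conductor of the
maximal abelian subextension has norm at most $e^{2\gamma}$. Put $m=[K:\Q]$.
Every ideal class of $K$ contains an integral ideal of norm at most
$D_K^{1/2}$, so $h_K\le D_K\zeta_K(2)\le2^mD_K$. Class field theory gives
$|G^\ab|\le2^mh_Ke^{2\gamma}\le e^{4\gamma}$.
\end{proof}

\subsection{Stable lattices}

A \emph{Euclidean lattice} is a discrete subgroup $\Lambda$ of a Euclidean
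space. Its covolume $\det\Lambda$ and its covering radius $\mu(\Lambda)$
are computed in its real span $\Lambda_\R$; the zero lattice has
covolume $1$. If $\Lambda_1\subseteq\Lambda$ is saturated, we identify
$\Lambda/\Lambda_1$ with the projection of $\Lambda$ to the orthogonal
complement of $\Lambda_1$. Then
\begin{equation}\label{eq:lattice-extension}
 \det\Lambda=\det\Lambda_1\cdot\det(\Lambda/\Lambda_1),\qquad
 \mu(\Lambda)^2\le\mu(\Lambda_1)^2+\mu(\Lambda/\Lambda_1)^2.
\end{equation}
Call $\Lambda$ \emph{stable} if $\det\Lambda=1$ and every sublattice, of
any rank, has covolume at least $1$. Every quotient lattice then has
covolume at most $1$. A Euclidean lattice has a unique chain of
saturated sublattices
\[
 0=\Lambda_0\subsetneq\Lambda_1\subsetneq\cdots\subsetneq\Lambda_k=\Lambda
\]
such that $\Lambda_i/\Lambda_{i-1}$ is a stable lattice dilated by a
factor $\delta_i$, with $\delta_1<\cdots<\delta_k$. This is its
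\emph{canonical filtration}; see \cite{Grayson} or \cite[Section~2]{RegevSD}.

\begin{theorem}[Regev--Stephens-Davidowitz, Klartag--Lehec]\label{thm:covering}
There is an absolute constant $C_0\ge1$ such that every stable lattice
of rank $n$ has covering radius at most $C_0\sqrt n$.
\end{theorem}

Indeed, \cite[Theorem~6.7]{RegevSD} bounds the covering radius by an
absolute multiple of $\sqrt n$ times the supremum of the isotropic
constants of symmetric convex bodies. That supremum is finite by
\cite{KlartagLehec}.

\begin{lemma}\label{lem:stable-metric}
Let $G$ be a finite group. Every $G$-lattice has a $G$-invariant inner
product for which it is stable.
\end{lemma}

\begin{proof}
Choose any invariant inner product. By uniqueness, $G$ preserves the
canonical filtration. Rescale the inner product on the orthogonal
complement of $\Lambda_{i-1}$ in $(\Lambda_i)_\R$, for each $i$, so that
all the quotients $\Lambda_i/\Lambda_{i-1}$ become stable. The new inner
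product is invariant and gives $\Lambda$ covolume $1$. The covolume of a
sublattice $\Lambda'$ is at least the product of the covolumes of the
images of $\Lambda'\cap\Lambda_i$ in $\Lambda_i/\Lambda_{i-1}$, and so is
at least $1$.
\end{proof}

\begin{lemma}\label{lem:H1-lattice}
Let $G$ be a finite group and let $\Lambda$ be a $G$-lattice of rank $n$
with $\Lambda^G=0$. Then $|H^1(G,\Lambda)|\le2^n$.
\end{lemma}

\begin{proof}
The finite group $H^1(G,\Lambda)$ is isomorphic to $\Lambda'/\Lambda$, where
\[
 \Lambda'=\{x\in\Lambda\otimes\Q:(g-1)x\in\Lambda\text{ for all }g\in G\}.
\]
Use Lemma~\ref{lem:stable-metric} to make $\Lambda'$ stable. List the
elements of $G$ as $g_1,\ldots,g_k$, and put
$W_i=\sum_{j\le i}(g_j-1)\Lambda_\R$. Since $\Lambda^G=0$, we have
$W_k=\Lambda_\R$. The operator $g_i-1$ induces a surjection
$\Lambda_\R\to W_i/W_{i-1}$ of norm at most $2$ with rational kernel.
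Quotient lattices of $\Lambda'$ have covolume at most $1$, so the image
of $\Lambda'$ has covolume at most $2^{\dim W_i/W_{i-1}}$. This image lies
in $(\Lambda\cap W_i)/(\Lambda\cap W_{i-1})$. Multiplying over $i$ gives
$[\Lambda':\Lambda]=\det\Lambda\le2^n$.
\end{proof}

\section{Proof of the regulator theorem}\label{sec:regulator}

This section proves Theorem~\ref{thm:regulator}. We pass to a congruence
subgroup of the units, bound from below the covering radius of each of
its sublattices, and apply this bound along the canonical filtration.

\subsection{Units and a congruence subgroup}\label{subsec:units}

Let $T$ be a torus of dimension $n$ over $\Q$, split by a finite Galois
extension $L\subset\mathbb C$ of $\Q$ with group $G$. Let $\Lambda$ be its
character lattice, and let $\Lambda^+$ be the sublattice fixed by complex
conjugation. The group of \emph{units} of $T$ is
\[
 U_T=\Hom_G(\Lambda,\cO_L^\times)\subseteq T(\Q).
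\]
It is finitely generated, of the same rank as $\Lambda^+/\Lambda^G$
\cite{OnoArithmetic}. For a subgroup $U$ of finite index in $U_T$, put
$R(U)=\bigl|\det(\log|u_j(\lambda_i)|)\bigr|$, where the $u_j$ form a basis
of $U$ modulo torsion and the $\lambda_i$ form a basis of
$\Lambda^+/\Lambda^G$. By definition, $R_T=R(U_T)$ and $w_T$ is the order
of the torsion subgroup of $U_T$. Thus
\begin{equation}\label{eq:regulator-index}
 \frac{R(U)}{|U_{\mathrm{tors}}|}=[U_T:U]\,\frac{R_T}{w_T}.
\end{equation}
Fix $q=2^{500}$, and set
\[
 U(q)=\{u\in U_T:u(\lambda)\equiv1\bmod q\cO_L\text{ for all }\lambda\in\Lambda\}.
\]

\begin{lemma}\label{lem:congruence}
The group $U(q)$ is torsion-free, and $[U_T:U(q)]\le(3q)^n$.
\end{lemma}

\begin{proof}
A root of unity congruent to $1$ modulo $4$ equals $1$, which gives the
first assertion. Let $\mathcal T$ be the N\'eron model of finite type of
$T$ over $\Z_2$. We use the following standard facts, collected in
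\cite[Section~2.2]{UllmoYafaev}. The group scheme $\mathcal T$ is smooth,
and $\mathcal T(\Z_2)$ is the maximal compact subgroup of $T(\Q_2)$.
For every place $w\mid2$ of $L$, every character of $T$ extends to a
homomorphism $\mathcal T_{\cO_{L_w}}\to\mathbb G_m$. The component group
of the special fiber has order $|H^1(I,\Lambda_1)|$, where $I\le G$ is an
inertia group and $\Lambda_1$ is an $I$-lattice of rank at most $n$ with
$\Lambda_1^I=0$.

It follows that the kernel of $U_T\to\mathcal T(\Z/q)$ is contained in
$U(q)$. The special fiber has at most $2^n$ components by
Lemma~\ref{lem:H1-lattice}. Its identity component is the product of a
torus and a unipotent group, and so has at most $3^n$ points over $\F_2$.
By smoothness, $|\mathcal T(\Z/q)|\le6^n(q/2)^n$.
\end{proof}

Equip $\Lambda$ with a $G$-invariant inner product for which it is stable.
For $u\in U_T$, define $x(u)\in\Lambda^+_\R$ by
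\[
 \log|u(\lambda)|=\langle\lambda,x(u)\rangle\qquad(\lambda\in\Lambda).
\]
Invariance of the inner product gives
\begin{equation}\label{eq:conjugates}
 |g(u(\lambda))|=|u(g\lambda)|\le e^{\|\lambda\|\,\|x(u)\|}\qquad(g\in G).
\end{equation}
Only finitely many integers of $L$ have all their conjugates below a given
bound. Hence $x$ has finite kernel and discrete image. In particular, $x$
identifies $U(q)$ with a Euclidean lattice.

\subsection{An interpolation determinant}

\begin{proposition}\label{prop:determinant}
Every subgroup $U\le U(q)$ of rank $s\ge1$ satisfies
\[
 \mu(\Lambda)\,\mu(x(U))>s/1000.
\]
\end{proposition}

\begin{proof}
Suppose not. Put $a=100\mu(\Lambda)$ and $b=10s/a$, so that
\[
 ab=10s,\qquad\mu(\Lambda)=a/100,\qquad\mu(x(U))\le b/100.
\]

\medskip\noindent\textbf{1. Constructing the determinant.}
Put $M=4^s$. The ball of radius $4$ about the origin in the span of $x(U)$
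contains points $y_1,\ldots,y_M$ at mutual distances at least $1$, because
the unit balls around a maximal set of such points cover it. Choose
$\lambda_i\in\Lambda$ and $u_i\in U$ with
\[
 \|\lambda_i-ay_i\|\le a/100,\qquad\|x(u_i)-by_i\|\le b/100,
\]
and put
\[
 \Delta=\det\bigl(u_j(\lambda_i)\bigr)_{1\le i,j\le M}\in\cO_L.
\]

\medskip\noindent\textbf{2. Nonvanishing.}
We have $\langle\lambda_i,x(u_j)\rangle=10s(\langle y_i,y_j\rangle+e_{ij})$,
where $|e_{ij}|\le8/100+1/100^2<1/8$. Multiply row $i$ by
$e^{-5s\|y_i\|^2}$ and column $j$ by $e^{-5s\|y_j\|^2}$. The $(i,j)$ entry
now has absolute value
\[
 \exp\bigl(-5s\|y_i-y_j\|^2+10s\,e_{ij}\bigr).
\]
This is at least $e^{-5s/4}$ on the diagonal and at most $e^{-15s/4}$ off
it. Since $e^{5s/2}>M$, the rescaled matrix is strictly diagonally
dominant. Therefore $\Delta\ne0$.

\medskip\noindent\textbf{3. Bounding the conjugates.}
We have $\|\lambda_i\|\,\|x(u_j)\|\le(4.01)^2ab\le161s$. By
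\eqref{eq:conjugates}, every conjugate of $\Delta$ has absolute value at most
\[
 M!\,e^{161sM}\le e^{163sM}.
\]

\medskip\noindent\textbf{4. Divisibility.}
Let $\varepsilon_1,\ldots,\varepsilon_s$ be a basis of $U$, and write
$u_j=\prod_k\varepsilon_k^{m_{jk}}$. Multiplying all the $u_j$ by one
element of $U$ changes $\Delta$ by a unit, so in this step we may assume
that all $m_{jk}\ge0$. Put $z_{ik}=\varepsilon_k(\lambda_i)-1\in q\cO_L$.
The binomial theorem gives the finite expansion
\[
 u_j(\lambda_i)=\sum_{\nu\in\Z_{\ge0}^s}
 \Bigl(\prod_kz_{ik}^{\nu_k}\Bigr)\Bigl(\prod_k\binom{m_{jk}}{\nu_k}\Bigr).
\]
By the Cauchy--Binet formula, $\Delta$ is a sum of terms indexed by sets
$\mathcal N$ of $M$ distinct multi-indices. The term indexed by
$\mathcal N$ is divisible by $q^{\sum_{\nu\in\mathcal N}|\nu|}$, where
$|\nu|=\sum_k\nu_k$. Only $\binom{2s-1}{s}\le M/2$ multi-indices have
$|\nu|<s$. Hence $q^{sM/2}$ divides $\Delta$.

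Taking the norm of the nonzero algebraic integer $\Delta/q^{sM/2}$ now
gives $\log q\le326$. This is false, since $\log q=500\log2>346$.
\end{proof}

\subsection{Completion of the regulator proof}

\begin{proof}[Proof of Theorem~\ref{thm:regulator}]
Suppose first that $T$ is anisotropic, that is, $\Lambda^G=0$. Let
$0=X_0\subsetneq\cdots\subsetneq X_k$ be the canonical filtration of
$x(U(q))$, with dilation factors $\delta_1<\cdots<\delta_k$. Let $s_i$ be
the rank of $X_i$. By Theorem~\ref{thm:covering} and
\eqref{eq:lattice-extension},
\[
 \mu(\Lambda)\le C_0\sqrt n,\qquad
 \mu(X_i)^2\le C_0^2\sum_{j\le i}(s_j-s_{j-1})\delta_j^2\le C_0^2s_i\delta_i^2.
\]
Proposition~\ref{prop:determinant} gives $\delta_i\ge c_1\sqrt{s_i/n}$,
where $c_1=1/(1000C_0^2)$. Since $s_k\le n$ and $c_1\le1$,
\[
 \det x(U(q))=\prod_{i=1}^k\delta_i^{s_i-s_{i-1}}
 \ge\prod_{s=1}^{n}c_1\sqrt{s/n}\ge\bigl(c_1e^{-1/2}\bigr)^n.
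\]
The lattices $x(U(q))$ and $\Lambda^+$ have the same span, so
$R(U(q))=\det\Lambda^+\cdot\det x(U(q))$. Stability gives
$\det\Lambda^+\ge1$. Equation \eqref{eq:regulator-index} and
Lemma~\ref{lem:congruence} now give
\[
 R_T/w_T\ge\bigl(c_1e^{-1/2}/(3q)\bigr)^n.
\]

For general $T$, let $T_1$ be the anisotropic subtorus with character
lattice $\Lambda/\Lambda^G$. Then $U_{T_1}$ is the kernel of
$U_T\to\Hom(\Lambda^G,\{\pm1\})$, and so has index at most $2^n$. Moreover,
$\Lambda^+/\Lambda^G$ has finite index in $(\Lambda/\Lambda^G)^+$. Thus
$R(U_{T_1})$, computed in $T$, is at least $R_{T_1}$. By
\eqref{eq:regulator-index}, $R_T/w_T\ge2^{-n}R_{T_1}/w_{T_1}$.
\end{proof}

\section{Solvable Artin \texorpdfstring{$L$}{L}-functions at \texorpdfstring{$s=1$}{s=1}}\label{sec:Lvalue}

We prove Theorem~\ref{thm:Lvalue}. The principle, which goes back to Ihara
\cite{Ihara}, is that a field of large degree and small root discriminant
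has relatively few primes of small norm. It applies directly only to
permutation characters. We therefore begin by majorizing the normalized
absolute square of a primitive character by a normalized permutation
character with few orbits.

\subsection{Primitive solvable linear groups}

An irreducible character is \emph{primitive} if it is not induced from a
proper subgroup. In this subsection and the next, $G$ is a finite solvable
group with a faithful primitive character $\chi$. Let $Z$ be the center
of $G$, which is cyclic, and let $F$ be its Fitting subgroup. Put
\[
 A=F/Z,\qquad a=\log_2|A|.
\]
The following facts are classical. We include the short proofs.

\begin{lemma}\label{lem:primitive}
With this notation:
\begin{enumerate}
\item The group $A$ is abelian, the commutator pairing $A\times A\to Z$
is nondegenerate, and $A$ is a direct sum of irreducible $G$-modules.
\item We have $|G|\le2^{4a^2}|G^\ab|$.
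\item If $\chi(g)\ne0$, then $g$ centralizes the inverse image in $F$
of $C_A(g)$.
\item Every $g\in G$ satisfies $|\chi(g)|^2/\chi(1)^2\le|C_A(g)|/|A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Clifford's theorem, every abelian normal subgroup of $G$ is central.
In particular, $Z(F)=Z$. If $F$ had nilpotency class $k\ge3$, the
$(k-1)$st term of its lower central series would be abelian and
noncentral. Hence $A$ is abelian and the pairing is nondegenerate. For a
submodule $A_0$, the inverse image of $A_0\cap A_0^\perp$ is abelian and
normal, so $A=A_0\oplus A_0^\perp$. This proves (1).

If $g$ acts trivially on $A$, then $y\mapsto[y,g]$ defines a homomorphism
$A\to Z$. By nondegeneracy, some element of $F$ defines the same
homomorphism. Since $C_G(F)\le F$ in a solvable group, we get $g\in F$.
Thus $|G/Z|\le|A|\,|\Aut(A)|\le2^{a+a^2}\le2^{2a^2}$. Taking determinants
of scalar matrices gives $|Z|\le\chi(1)|G^\ab|$, and $\chi(1)\le|G/Z|$.
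This proves (2).

If $y\in F$ and $1\ne[g,y]\in Z$, then $g$ is conjugate to a nontrivial
scalar multiple of itself, so $\chi(g)=0$. This proves (3), and shows
that $\chi$ vanishes on $F\setminus Z$. In a unitary representation
affording $\chi$, representatives of the cosets of $Z$ in $F$ are
therefore orthogonal for the Hilbert--Schmidt inner product. Bessel's
inequality gives
\[
 \sum_{y\in F/Z}|\chi(gy)|^2\le\chi(1)^2.
\]
The $F$-conjugates of $g$ meet $[A:C_A(g)]$ cosets of $Z$ in $gF$, and (4)
follows.
\end{proof}

\subsection{Majorization by a permutation character}

For a nonempty finite $G$-set $\Omega$, let $\phi_\Omega(g)$ be the
proportion of points of $\Omega$ fixed by $g$. We use Seress's theorem
\cite{Seress} that a solvable primitive permutation group has a base of
size at most four. Equivalently, a finite faithful irreducible module for
a solvable group contains three vectors whose common stabilizer is trivial.
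The same holds for a faithful direct sum of irreducible modules, by
choosing the vectors in each summand and adding them.

\begin{proposition}\label{prop:majorant}
Let $J\ge2$, put $b=\log_2(2J)$, and suppose that $a\ge13b^3$. There is
a $G$-set $\Omega$ with at most $|\Omega|/J$ orbits such that
\begin{equation}\label{eq:majorant}
 \frac{|\chi(g)|^2}{\chi(1)^2}\le\phi_\Omega(g)+\frac1J\qquad(g\in G).
\end{equation}
\end{proposition}

\begin{proof}
If $G$ has at most $|A|/J$ orbits on $A$, take $\Omega=A$ and apply
Lemma~\ref{lem:primitive}(4). Assume that it has more. Write $A$
additively, and let $X$ be the set of its elements with orbit of size at
most $2J=2^b$. There are at most $|X|+|A|/(2J)$ orbits, so
$|X|>2^{-b}|A|$. Also $0\in X=-X$. The subgroup $A_0$ generated by $X$ is
a submodule of index at most $2^b$.

\medskip\noindent\textbf{1. The action on $A_0$ has small image.}
We use a covering argument of the kind introduced by Ruzsa. Start with the
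subgroup $W=0$. As long as some $y\in X+X+X$ lies outside $X+X+W$, replace
$W$ by $W+\langle y\rangle$. The sets $X+W$ and $y+X+W$ are disjoint, so
each step at least doubles $|X+W|$. The process therefore stops after at
most $b$ steps. At that point $X+X+W$ is closed under addition of elements
of $X$, so it equals $A_0$.

Every element of $A_0$ thus lies in a subgroup generated by at most $2+3b$
elements of $X$. Since $b\ge2$, its orbit has size at most
$2^{b(2+3b)}\le2^{4b^2}$. By Lemma~\ref{lem:primitive}(1) and Seress's
theorem, the image of $G$ in $\Aut(A_0)$ has order at most $2^{12b^2}$.

\medskip\noindent\textbf{2. The large values of $\chi$ lie in a subgroup of large index.}
Put
\[
 B=\{g\in G:|\chi(g)|^2>\chi(1)^2/J\},
\]
and let $N$ be the subgroup generated by $B$. It is normal in $G$. Its
image in $\Aut(A_0)$ is generated by the images of at most $12b^2$
elements of $B$. Each $g\in B$ has $[A:C_A(g)]<J\le2^b$ by
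Lemma~\ref{lem:primitive}(4). Hence $A_1=C_{A_0}(N)$ satisfies
\[
 |A_1|\ge2^{a-b-12b^3}\ge J.
\]
Let $F_1$ be the inverse image of $A_1$ in $F$. By
Lemma~\ref{lem:primitive}(3), every element of $B$ centralizes $F_1$.
Nondegeneracy of the pairing gives
\[
 [G:N]\ge[G:C_G(F_1)]\ge[F:C_F(F_1)]=|A_1|\ge J.
\]
Take $\Omega=G/N$. It has one orbit, and $\phi_\Omega$ equals $1$ on $B$,
so \eqref{eq:majorant} holds.
\end{proof}

\subsection{Moving away from \texorpdfstring{$s=1$}{s=1}}

Let $L/K$ be a finite Galois extension with group $G$. Put
$\gamma=\gamma(L/K)$ and $Q=|G|\gamma$. For a character $\psi$ of $G$ and
a point $\rho$ with $0<\re\rho<1$, let $n_\psi(\rho)\in\Z$ be the order of
vanishing of $L(s,\psi)$ at $\rho$. For $1<\sigma\le2$, we have
\begin{equation}\label{eq:hadamard}
 -\re\frac{L'}{L}(\sigma,\psi)+\sum_\rho n_\psi(\rho)\re\frac1{\sigma-\rho}
 \le\langle\psi,1\rangle\Bigl(\frac1{\sigma-1}+1\Bigr)+\frac12\log\fc(\psi).
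\end{equation}
Indeed, Hadamard factorization expresses the left side as
$\langle\psi,1\rangle(\frac1{\sigma-1}+\frac1\sigma)+\frac12\log\fc(\psi)$
plus the logarithmic derivative of the gamma factor. This identity holds
for Hecke $L$-functions \cite[Theorem~5.6]{IwaniecKowalski} and extends to
$\psi$ by Brauer induction. The gamma factor is a product of copies of
$\Gamma_\R(s)$ and $\Gamma_\R(s+1)$, and $\Gamma_\R'/\Gamma_\R$ is negative
on $[1,3]$.

In particular, Lemma~\ref{lem:basic}(1) gives, for every intermediate
field $E$,
\begin{equation}\label{eq:dedekind}
 -\frac{\zeta_E'}{\zeta_E}(\sigma)+\sum_{\rho}\re\frac1{\sigma-\rho}
 \le\frac1{\sigma-1}+[E:K]\gamma.
\end{equation}
Here $\rho$ runs over the nontrivial zeros of $\zeta_E$ with multiplicity,
and all terms on the left are nonnegative.

The next lemma uses the method of Heilbronn characters, following Stark
\cite{Stark} and Foote--Murty \cite{FooteMurty}.

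\begin{lemma}\label{lem:shift}
Every nontrivial irreducible character $\chi$ of $G$ satisfies
\[
 \log|L(1,\chi)|\le\log|L(1+1/Q,\chi)|+884.
\]
\end{lemma}

\begin{proof}
Fix $\rho$, let $\nu$ be the order of vanishing of $\zeta_L$ at $\rho$, and
put $\theta=\sum_\psi n_\psi(\rho)\psi$, summed over the irreducible
characters. By Frobenius reciprocity and the holomorphy of Hecke
$L$-functions at $\rho$, the restriction of $\theta$ to any cyclic subgroup
is a sum of $\theta(1)=\nu$ linear characters. Thus $|\theta(g)|\le\nu$ for
all $g$, and
\[
 \sum_\psi n_\psi(\rho)^2\le\nu^2,\qquad\sum_\psi n_\psi(\rho)\psi(1)=\nu.
\]
Consequently $|n_\chi(\rho)|\le\nu$, and $n_\chi(\rho)<0$ is possible only
if $\nu\ge2$.

A multiple zero $\rho$ of $\zeta_L$ has $|1-\rho|>1/(20Q)$. Otherwise, at
$\sigma=1+1/(2Q)$, it would contribute at least $400Q/121>3Q$ to the left
side of \eqref{eq:dedekind} with $E=L$. Put $\sigma_0=1+1/Q$. For such a
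zero and $1<\sigma\le\sigma_0$, we get
$|\sigma_0-\rho|\le21|1-\rho|\le21|\sigma-\rho|$, and hence
\[
 \re\frac1{\sigma-\rho}\le441\re\frac1{\sigma_0-\rho}.
\]
By \eqref{eq:dedekind}, the sum of $\re1/(\sigma_0-\rho)$ over the
nontrivial zeros of $\zeta_L$ is at most $2Q$. Also
$\frac12\log\fc(\chi)\le2Q$ by Lemma~\ref{lem:basic}(2). Discarding the
terms with $n_\chi(\rho)>0$ in \eqref{eq:hadamard}, we obtain
$-\re(L'/L)(\sigma,\chi)\le884Q$. The function $L(s,\chi)$ is holomorphic
and nonzero at $s=1$, so we may integrate from $1$ to $\sigma_0$.
\end{proof}

\subsection{Proof of the \texorpdfstring{$L$}{L}-value theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Lvalue}]
We may assume that $\chi$ is irreducible. Write $\chi=\Ind_H^G\chi_1$ with
$\chi_1$ primitive, and replace $L/K$ by $L^{\ker\chi_1}/L^H$. This does
not change the $L$-function, and by Lemma~\ref{lem:basic}(1) it does not
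increase $\gamma\chi(1)$. We may thus assume that $\chi$ is nontrivial,
faithful and primitive.

Let $a$ be as in Lemma~\ref{lem:primitive}. Part (2) of that lemma and
Lemma~\ref{lem:basic}(3) give $\log Q\le5\gamma+4a^2$. If $a$ exceeds a
suitable absolute constant, apply Proposition~\ref{prop:majorant} with
$J=a^4$. Otherwise, let $J=1$ and let $\Omega$ be a point. In both cases,
$\Omega$ has at most $|\Omega|/J$ orbits, \eqref{eq:majorant} holds, and
\begin{equation}\label{eq:J-choice}
 J^{-1/2}\log Q\le C\gamma.
\end{equation}

For a class function $f$ on $G$ and $0<t\le1$, define
\[
 \cM_t(f)=\sum_v\sum_{k\ge1}\frac{f(v^k)\log Nv}{(Nv)^{k(1+t)}}.
\]
Here $v$ runs over the finite places of $K$, and $f(v^k)$ is the mean of
$f$ on the coset of inertia containing the $k$th power of a Frobenius
element at $v$. The functional $\cM_t$ is positive, and
$\cM_t(\psi)=-(L'/L)(1+t,\psi)$ for every character $\psi$. Apply
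\eqref{eq:dedekind} to $K$ and to the field attached to each orbit of
$\Omega$. This gives
\[
 \cM_t(1)\le\frac1t+\gamma,\qquad\cM_t(\phi_\Omega)\le\frac1{Jt}+\gamma.
\]
The Cauchy--Schwarz inequality and \eqref{eq:majorant} yield
\[
 \frac{|\cM_t(\chi)|}{\chi(1)}
 \le\Bigl(2\Bigl(\frac1t+\gamma\Bigr)\Bigl(\frac1{Jt}+\gamma\Bigr)\Bigr)^{1/2}
 \le2\Bigl(\frac1{t\sqrt J}+\sqrt{\frac\gamma t}+\gamma\Bigr).
\]
Integrate over $1/Q\le t\le1$. Since
$\log|L(2,\chi)|\le\chi(1)\log\zeta_K(2)\le\gamma\chi(1)$, we get
\[
 \log|L(1+1/Q,\chi)|\le\chi(1)\bigl(2J^{-1/2}\log Q+7\gamma\bigr).
\]
The theorem follows from \eqref{eq:J-choice} and Lemma~\ref{lem:shift}.
\end{proof}

\section{Class numbers of tori and first cohomology}\label{sec:cohomology}

Throughout this section, $L/K$ is a finite Galois extension with solvable
group $G$, and $\gamma=\gamma(L/K)$. We bound the class numbers of the tori
split by $L$ and deduce Theorem~\ref{thm:cohomology} by duality.

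\subsection{A class number bound}

The \emph{class group} of a torus $T$ over $K$ is the quotient of its group
of finite adelic points by $T(K)$ and the maximal compact subgroup. Let
$h_T$ be its order. We write $\Sha^i(K,-)$ for the subgroup of everywhere
locally trivial classes in $H^i(K,-)$.

\begin{proposition}\label{prop:class-number}
Let $\Lambda$ be a $G$-lattice of rank $r$ with $\Lambda^G=0$, and let $T$
be the torus over $K$ with character lattice $\Lambda$. Then
\[
 \log\bigl(h_T\,|\Sha^1(K,T)|\bigr)\le C\gamma r.
\]
\end{proposition}

\begin{proof}
Let $\chi$ be the character of $\Lambda$. The Weil restriction
$T_0=\Res_{K/\Q}T$ is anisotropic of dimension $n=[K:\Q]r\le\gamma r$.
It has the same class group as $T$ and, by Shapiro's lemma, the same
$\Sha^1$. Its character lattice $\Lambda_0$ is induced from $\Lambda$, and
so has $L$-function $L(s,\chi)$ and Artin conductor $\fc(\chi)$.

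Shyr's class number formula \cite{Shyr} and Ono's formula for the Tamagawa
number \cite{OnoTamagawa} state that
\[
 h_{T_0}R_{T_0}=w_{T_0}\,\tau_{T_0}\,L(1,\chi)\,D_{T_0}^{1/2},\qquad
 \tau_{T_0}=\frac{|H^1(\Q,\Lambda_0)|}{|\Sha^1(\Q,T_0)|}.
\]
Here $D_{T_0}$ is the quasi-discriminant, normalized as in
\cite[Section~2.1]{UllmoYafaev}. By \cite[Proposition~3.1]{UllmoYafaev},
it is the Artin conductor divided by an archimedean factor and by squares
of orders of component groups, all of which are at least $1$. Thus
$D_{T_0}\le\fc(\chi)$. Theorem~\ref{thm:regulator} and
Lemma~\ref{lem:H1-lattice} give
\[
 h_T\,|\Sha^1(K,T)|\le(2/c)^n\,L(1,\chi)\,\fc(\chi)^{1/2}.
\]
Now apply Theorem~\ref{thm:Lvalue} and Lemma~\ref{lem:basic}(2).
\end{proof}

\subsection{Proof of the cohomology theorem}

We use Tate's Euler characteristic formulas and the local and global
duality theorems for tori; see \cite[Chapter~I, Sections~2, 4 and~5]{Milne}.

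\begin{proof}[Proof of Theorem~\ref{thm:cohomology}]
Write $V=\Lambda'/\Lambda$, where $\Lambda\subseteq\Lambda'$ are
$G$-lattices of rank $r$.

\medskip\noindent\textbf{1. Removing the invariants.}
Let $V_0$ be the image of $(\Lambda')^G$ in $V$. By
Lemma~\ref{lem:basic}(3), $G^\ab$ is generated by at most $6\gamma$
elements, so $|H^1(G,V_0)|\le|V|^{6\gamma}$. The module $V/V_0$ is a
quotient of the lattice $\Lambda'/(\Lambda')^G$, which has no nonzero
invariants. We may therefore assume that $(\Lambda')^G=0$.

\medskip\noindent\textbf{2. Imposing local conditions.}
Let $\Sigma$ consist of the archimedean places of $K$ and the places
ramified in $L$. At a finite place, local duality and the local Euler
characteristic formula give
\begin{equation}\label{eq:local-H1}
 |H^1(K_v,V)|\le|V|^2\,\bigl[\cO_{K_v}:|V|\cO_{K_v}\bigr].
\end{equation}
At an archimedean place, $|H^1(K_v,V)|\le|V|$. Let $Y\le H^1(G,V)$ be the
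subgroup of classes whose image in $H^1(K_v,V)$ vanishes for all
$v\in\Sigma$. By Lemma~\ref{lem:basic}(2), its index is at most
$|V|^{6\gamma+2[K:\Q]}\le|V|^{8\gamma}$.

The kernel of the connecting map $H^1(G,V)\to H^2(G,\Lambda)$ is a quotient
of $H^1(G,\Lambda')$, and so has order at most $2^r$ by
Lemma~\ref{lem:H1-lattice}. Inflation $H^2(G,\Lambda)\to H^2(K,\Lambda)$ is
injective, because it agrees with inflation on $H^1$ with coefficients in
$\Lambda\otimes\Q/\Z$. Let $Y'$ be the image of $Y$ in $H^2(K,\Lambda)$. Then
\begin{equation}\label{eq:H1-reduction}
 |H^1(G,V)|\le2^r\,|V|^{8\gamma}\,|Y'|.
\end{equation}

\medskip\noindent\textbf{3. Pairing with the class group.}
Let $T$ be the torus over $K$ with character lattice $\Lambda$. For
$\alpha\in Y'$ and an adelic point $(t_v)$ of $T$, put
\[
 \psi_\alpha((t_v))=\sum_v\operatorname{inv}_v(\alpha_v\smile t_v)\in\Q/\Z.
\]
The terms with $v\in\Sigma$ vanish because $\alpha_v=0$. Suppose that
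$v\notin\Sigma$ and that $t_v$ lies in the maximal compact subgroup of
$T(K_v)$. For a place $w\mid v$ of $L$, the cup product then comes from
$H^2(\Gal(L_w/K_v),\cO_{L_w}^\times)$. This group is zero since $L_w/K_v$ is
unramified. Thus the sum is finite. It vanishes on $T(K)$ by the reciprocity
law, so $\psi_\alpha$ is a character of the class group of $T$.

If $\psi_\alpha=0$, local duality gives $\alpha_v=0$ at every finite place,
and hence $\alpha\in\Sha^2(K,\Lambda)$. By global duality, this group is
dual to $\Sha^1(K,T)$. Therefore
\[
 |Y'|\le h_T\,|\Sha^1(K,T)|.
\]
Proposition~\ref{prop:class-number} and \eqref{eq:H1-reduction} complete
the proof.
\end{proof}

\section{Finite generation and finite presentation}\label{sec:generation}

Fix a nonempty finite set of primes $\pi$; for $\pi=\varnothing$ there is
nothing to prove.

\subsection{Lifting irreducible modules to lattices}

For $\ell\in\pi$, the closed subgroup generated by $\ell$ in
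$\prod_{p\in\pi\setminus\{\ell\}}\Z_p^\times$ has finite index. Indeed, a
power of $\ell$ lies in the open subgroup
$\prod_p(1+2p\Z_p)\simeq\prod_p\Z_p$ and has nontrivial image in every
factor. Let $i_\pi$ be the largest of these indices, and put
$P=\prod_{p\in\pi}p$.

We need two results from character theory. The first is Isaacs's canonical
form of the Fong--Swan theorem \cite{Isaacs}. A finite solvable group $G$
has a set $B_{\ell'}(G)$ of irreducible complex characters, stable under
$\Gal(\overline\Q/\Q)$, which restriction to the $\ell$-regular elements
maps bijectively onto the irreducible Brauer characters. The second is
Solomon's theorem on Schur indices \cite{Solomon}. It implies that an
irreducible character $\chi$ of a $\pi$-group is afforded by a
representation over the field generated by its values and the $4P$th roots
of unity.

\begin{lemma}\label{lem:lift}
Let $G$ be a solvable $\pi$-group, let $\ell\in\pi$, and let $V$ be an
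irreducible $\F_\ell[G]$-module. Then $V$ is a quotient of a $G$-lattice
of rank at most $4Pi_\pi\dim V$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the Brauer character of an irreducible constituent of
$V\otimes\overline\F_\ell$. Let $N$ be the largest divisor of $|G|$ prime
to $\ell$. The values of $\varphi$ lie in the $N$th cyclotomic field, whose
Galois group is $(\Z/N)^\times$. Let $f$ be the size of the orbit of
$\varphi$ under the subgroup generated by $\ell$. The members of this orbit
are the Frobenius twists of $\varphi$, and all of them occur in
$V\otimes\overline\F_\ell$. Hence
\[
 f\varphi(1)\le\dim V,\qquad[\Q(\varphi):\Q]\le i_\pi f.
\]

Let $\chi\in B_{\ell'}(G)$ be the lift of $\varphi$. By uniqueness, every
automorphism of $\overline\Q$ fixing $\varphi$ fixes $\chi$, so
$\Q(\chi)=\Q(\varphi)$. Solomon's theorem realizes $\chi$ over a number
field of degree at most $4Pi_\pi f$. Regard this representation as a
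$\Q[G]$-module and choose a $G$-stable lattice $\Lambda_1$ of full rank in
it. The rank is at most $4Pi_\pi\dim V$. The Brauer character of
$\Lambda_1/\ell\Lambda_1$ contains $\varphi$, so $V$ is one of its
composition factors. Thus $V$ is a quotient of a $G$-sublattice of
$\Lambda_1$.
\end{proof}

\subsection{From cohomology to generators}

The next lemma is the solvable case of the crown reduction used in
\cite{PaganoShusterman,ShustermanZimmerman}. The argument is due to
Gasch\"utz \cite{Gaschutz}.

\begin{lemma}\label{lem:crown}
Let $G$ be a solvable $\pi$-group and let $k\ge0$ be an integer. Suppose
that $|H^1(G,V)|\le|V|^k$ for every $\ell\in\pi$ and every irreducible
$\F_\ell[G]$-module $V$. Then $d(G)\le k+2$.
\end{lemma}

\begin{proof}
The hypothesis passes to quotients, by injectivity of inflation. We argue
by induction on $|G|$ and assume $G\ne1$. Let $V$ be a minimal normal
subgroup, and choose a generating $(k+2)$-tuple of $G/V$. Suppose that none
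of its $|V|^{k+2}$ lifts generates $G$. Since $V$ is an irreducible module,
each lift then generates a complement to $V$. A complement contains exactly
one lift. But the number of complements is
\[
 |Z^1(G/V,V)|\le|V|\,|H^1(G/V,V)|\le|V|^{k+1},
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Suppose first that $L/K$ is finite, with group $G$. Let $\ell\in\pi$ and
let $V$ be an irreducible $\F_\ell[G]$-module. Since $\dim V\le2\log|V|$,
Theorem~\ref{thm:cohomology} and Lemma~\ref{lem:lift} give
\[
 \log|H^1(G,V)|\le C\,\gamma(L/K)\,(8Pi_\pi+1)\log|V|.
\]
As $\gamma(L/K)\ge1$, Lemma~\ref{lem:crown} proves the theorem with $C_\pi$
an absolute multiple of $Pi_\pi$.

For infinite $L/K$, every finite Galois subextension $E/K$ has
$\gamma(E/K)\le\gamma(L/K)$. By compactness, the generator rank of a
profinite group is the supremum of the generator ranks of its finite
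quotients.
\end{proof}

\subsection{Bounding the second cohomology}

Lubotzky \cite{Lubotzky} proved that a finitely generated profinite group
$\cG$ is finitely presented if and only if $\dim H^2(\cG,V)/\dim V$ is
bounded as $V$ runs over its finite irreducible modules in all
characteristics. We verify this condition by an Euler characteristic
argument, as Liu \cite{Liu} does for $G_{K,S}$.

\begin{proof}[Proof of Theorem~\ref{thm:presentation}]
Write $\cG=\cG^\pi_{K,S}=\Gal(L/K)$ and $m=[K:\Q]$. Tameness gives
\[
 m\log\rd_L\le\log D_K+\sum_{v\in S}\log Nv,
\]
so the bound for $d(\cG)$ follows from Theorem~\ref{thm:rank}.

Let $V$ be a finite irreducible $\cG$-module in characteristic $\ell$. If
$\ell\notin\pi$, then $H^2(\cG,V)=0$, so assume $\ell\in\pi$. Let $S'$ be
the union of $S$ and the places above the primes in $\pi$. Put
$\Pi=G_{K,S'}$ and $N=\ker(\Pi\to\cG)$. There is an exact sequence
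\[
 0\to H^1(\cG,V)\to H^1(\Pi,V)\to\Hom_\Pi(N,V)\to H^2(\cG,V)\to H^2(\Pi,V).
\]
Tate's global Euler characteristic formula gives
$\dim H^2(\Pi,V)\le\dim H^1(\Pi,V)$. Hence
\begin{equation}\label{eq:H2}
 \dim H^2(\cG,V)\le d(\cG)\dim V+2\dim\Hom_\Pi(N,V).
\end{equation}

For $v\in S'$, let $\Pi_v$ be the absolute Galois group of $K_v$. Let $I_v$
be its wild inertia subgroup if $v\in S$, and its inertia subgroup otherwise.
Each $I_v$ maps into $N$. Suppose that $\phi\in\Hom_\Pi(N,V)$ vanishes on
all of them. Then $\Pi/\ker\phi$ is a prosolvable pro-$\pi$ quotient of
$G_{K,S}$ with tame ramification, so $\phi=0$ by maximality of $\cG$. Thus
$\Hom_\Pi(N,V)$ embeds in $\bigoplus_{v\in S'}\Hom_{\Pi_v}(I_v,V)$.

The group $\Pi_v/I_v$ has a profinite presentation with at most one
relation. The local five-term sequence and \eqref{eq:local-H1} give
\[
 \dim\Hom_{\Pi_v}(I_v,V)\le\dim H^1(K_v,V)+\dim H^2(\Pi_v/I_v,V)
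 \le(m+3)\dim V.
\]
Substituting in \eqref{eq:H2}, we obtain
\[
 \dim H^2(\cG,V)\le\bigl(d(\cG)+2|S'|(m+3)\bigr)\dim V.
\]
The coefficient does not depend on $V$, so $\cG$ is finitely presented.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BombieriPila}
E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals},
Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{ChoLemkeOliverZaman}
P.~J. Cho, R.~J. Lemke Oliver and A.~Zaman,
\emph{Effective Brauer--Siegel theorems for Artin $L$-functions}, arXiv:2510.02309.

\bibitem{FooteMurty}
R.~Foote and V.~K. Murty, \emph{Zeros and poles of Artin $L$-series},
Math. Proc. Cambridge Philos. Soc. \textbf{105} (1989), 5--11.

\bibitem{FriedmanSkoruppa}
E.~Friedman and N.-P. Skoruppa, \emph{Relative regulators of number fields},
Invent. Math. \textbf{135} (1999), 115--144.

\bibitem{Gaschutz}
W.~Gasch\"utz, \emph{Die Eulersche Funktion endlicher aufl\"osbarer Gruppen},
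Illinois J. Math. \textbf{3} (1959), 469--476.

\bibitem{Grayson}
D.~R. Grayson, \emph{Reduction theory using semistability},
Comment. Math. Helv. \textbf{59} (1984), 600--634.

\bibitem{Harbater}
D.~Harbater, \emph{Galois groups with prescribed ramification},
in Arithmetic geometry (Tempe, AZ, 1993), Contemp. Math. \textbf{174} (1994), 35--60.

\bibitem{Ihara}
Y.~Ihara, \emph{How many primes decompose completely in an infinite unramified
Galois extension of a global field?}, J. Math. Soc. Japan \textbf{35} (1983), 693--709.

\bibitem{Isaacs}
I.~M. Isaacs, \emph{Characters of $\pi$-separable groups},
J. Algebra \textbf{86} (1984), 98--128.

\bibitem{IwaniecKowalski}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory},
Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{KlartagLehec}
B.~Klartag and J.~Lehec, \emph{Affirmative resolution of Bourgain's slicing
problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025).

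\bibitem{Laurent}
M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance},
Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{Liu}
Y.~Liu, \emph{Presentations of Galois groups of maximal extensions with
restricted ramification}, arXiv:2005.07329.

\bibitem{Lubotzky}
A.~Lubotzky, \emph{Pro-finite presentations}, J. Algebra \textbf{242} (2001), 672--690.

\bibitem{Milne}
J.~S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem{OnoArithmetic}
T.~Ono, \emph{Arithmetic of algebraic tori}, Ann. of Math. \textbf{74} (1961), 101--139.

\bibitem{OnoTamagawa}
T.~Ono, \emph{On the Tamagawa number of algebraic tori},
Ann. of Math. \textbf{78} (1963), 47--73.

\bibitem{PaganoShusterman}
C.~Pagano and M.~Shusterman, \emph{High rank and multiplicity in random and
perfect profinite groups}, arXiv:2609.30200.

\bibitem{Pollak}
B.~Pollak, \emph{Ramification in the inverse Galois problem}, arXiv:1905.01363.

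\bibitem{RegevSD}
O.~Regev and N.~Stephens-Davidowitz, \emph{A reverse Minkowski theorem},
Ann. of Math. \textbf{199} (2024), 1--49; numbering as in arXiv:1611.05979.

\bibitem{SawinWood}
W.~Sawin and M.~M. Wood, \emph{Distributions of unramified extensions of global
fields}, arXiv:2602.21032.

\bibitem{Seress}
\'A.~Seress, \emph{The minimal base size of primitive solvable permutation groups},
J. London Math. Soc. \textbf{53} (1996), 243--255.

\bibitem{Shafarevich}
I.~R. Shafarevich, \emph{Algebraic number fields},
Proc. Internat. Congr. Mathematicians (Stockholm, 1962), 163--176.

\bibitem{ShustermanZimmerman}
M.~Shusterman and G.~Zimmerman, \emph{Properties of the Sawin--Wood model for
unramified Galois groups of global fields}, arXiv:2611.33073.

\bibitem{Shyr}
J.-M. Shyr, \emph{On some class number relations of algebraic tori},
Michigan Math. J. \textbf{24} (1977), 365--377.

\bibitem{Solomon}
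L.~Solomon, \emph{The representation of finite groups in algebraic number fields},
J. Math. Soc. Japan \textbf{13} (1961), 144--164.

\bibitem{Stark}
H.~M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem},
Invent. Math. \textbf{23} (1974), 135--152.

\bibitem{Tsimerman}
J.~Tsimerman, \emph{Brauer--Siegel for arithmetic tori and lower bounds for Galois
orbits of special points}, J. Amer. Math. Soc. \textbf{25} (2012), 1091--1117.

\bibitem{UllmoYafaev}
E.~Ullmo and A.~Yafaev, \emph{Nombre de classes des tores de multiplication complexe
et bornes inf\'erieures pour les orbites galoisiennes de points sp\'eciaux},
Bull. Soc. Math. France \textbf{143} (2015), 197--228; numbering as in arXiv:1209.0942.

\bibitem{Zimmert}
R.~Zimmert, \emph{Ideale kleiner Norm in Idealklassen und eine
Regulatorabsch\"atzung}, Invent. Math. \textbf{62} (1981), 367--380.

\end{thebibliography}

\end{document}
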